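# Comparison forces divisibility: pure C\*-algebras and the Global Glimm Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a C\*-algebra is pure if and only if it has controlled comparison and the Global Glimm Property, if and only if it has strict comparison and is nowhere scattered. Quasitraces are not assumed to be traces. In particular, every simple non-elementary C\*-algebra with $m$-comparison for some $m$ is pure. For exact C\*-algebras, controlled comparison and nowhere scatteredness already imply pureness. We also show that nowhere scatteredness alone does not imply the Global Glimm Property.

## 1. Introduction

Let $A$ be a C\*-algebra. For $x\in\operatorname{Cu}(A)$, write $\hat x(\lambda)=\lambda(x)$, where $\lambda$ ranges over the functionals on $\operatorname{Cu}(A)$. These correspond to the lower semicontinuous 2-quasitraces on $A$. We use the following standard terms.

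- $A$ has *strict comparison* if $\hat y\le\gamma\hat z$ with $\gamma\in(0,1)$ implies $y\le z$. Equivalently, $(k+1)y\le kz$ implies $y\le z$ [ERS].
- $A$ is *almost divisible* if for all $x'\ll x$ and $k\ge1$ there is $y$ with $ky\le x$ and $x'\le(k+1)y$.
- $A$ is *pure* if it has both properties [W].
- $A$ has *controlled comparison* if for all $\gamma\in(0,1)$ and $d\ge 1$ there is $N$ such that the following holds. For $y,z$ dominated by classes from $M_d(A)_+$, the inequality $\hat y\le\gamma\hat z$ implies $ny\le nz$ for all $n\ge N$. This follows from $m$-comparison for any $m$ [APTV, §3].
- $A$ is *nowhere scattered* if no quotient of $A$ has a nonzero elementary ideal.
- $A$ has the *Global Glimm Property* if for all $a\in A_+$ and $\varepsilon>0$, the element $(a-\varepsilon)_+$ lies in the closed ideal generated by a square-zero element of $\overline{aAa}$.

Pureness implies the Global Glimm Property, which implies nowhere scatteredness. The *Global Glimm Problem* asks whether the last implication reverses [TV1].

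### Previous results

Antoine, Perera, Thiel and Vilalta [APTV, Theorem 5.7], extending [APRT2, Theorem 10.5], proved that $A$ is pure if and only if it has controlled comparison and is *functionally divisible*. The latter is a quantitative divisibility condition. They removed it for nowhere scattered algebras of real rank zero or stable rank one, and for simple unital non-elementary algebras with a unique quasitracial state. For a variant of the criterion, see [SV].

Thiel [T] recently proved that the Global Glimm Property and strict comparison *by traces* imply pureness. Thus an exact C\*-algebra is pure if and only if it has strict comparison and the Global Glimm Property. His proof uses additivity of traces, and quasitraces need not be additive [O1, BR]. For the resolution of the Toms–Winter conjecture, see [EHSSTW, O2]. In the traceless setting, exact weakly purely infinite C\*-algebras are purely infinite [O4].

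### New results

**Theorem A.** *For every C\*-algebra $A$, the following are equivalent.*

1. *$A$ is pure.*
2. *$A$ has controlled comparison and the Global Glimm Property.*
3. *$A$ has strict comparison and is nowhere scattered.*

*Suppose in addition that $A$ is exact, or that $A$ satisfies*

> (Fin) *no quotient of $A\otimes\mathcal K$ contains a nonzero properly infinite projection.*

*Then (1)–(3) are also equivalent to:*

4. *$A$ has controlled comparison and is nowhere scattered.*

Condition (2) replaces functional divisibility in [APTV] by the Global Glimm Property, which carries no quantitative information. Theorem A goes beyond the pureness theorem of [T] in three ways:

- It allows quasitraces that are not traces.
- Condition (2) weakens strict comparison to controlled comparison.
- Condition (3) weakens the Global Glimm Property to nowhere scatteredness.

For exact algebras, condition (4) makes both weakenings at once.

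Simple non-elementary C\*-algebras have the Global Glimm Property by Glimm's lemma. We therefore obtain the following, with no assumption on exactness, stable rank or quasitraces.

**Corollary B.** *For a simple non-elementary C\*-algebra, the following are equivalent: pureness, strict comparison, $m$-comparison for some $m$, and controlled comparison.*

The passage from nowhere scatteredness to the Global Glimm Property does need a hypothesis such as comparison.

**Theorem C.** *There is a separable, unital, nuclear, nowhere scattered C\*-algebra that does not contain two orthogonal full positive elements. Hence the Global Glimm Problem has a negative answer.*

The implication (3)⇒(1) settles the implication (3b)⇒(3a) of the non-simple Toms–Winter question in [APTV, §1.3], without nuclearity. Combined with the results announced in [O2, O3], Theorem A shows that controlled comparison, $\mathcal Z$-stability and finite nuclear dimension are equivalent for separable, nuclear, nowhere scattered algebras. No proof below depends on [T] or [O1]–[O4].

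I do not prove (4)⇒(1) for all C\*-algebras. That statement would contain the non-exact case of the Kirchberg–Rørdam question of whether weak pure infiniteness implies pure infiniteness.

### Method

Controlled comparison acts like a bound on stable rank, up to errors of arbitrarily small rank. Gaussian elimination, as in the stable rank theory of Vaserstein and Rieffel, then shows that a generic element of $\overline{a_1Aa_2}$ has almost maximal rank. Finitely many open dense conditions can be met simultaneously. This turns divisibility at each single quasitrace into divisibility at all quasitraces at once.

## 2. Preliminaries

Put $D=A\otimes\mathcal K$ and $S=\operatorname{Cu}(A)$. Write $\operatorname{her}(a)=\overline{aDa}$ and $\infty x=\sup_n nx$. Ideals are closed and two-sided. We use the basic theory of $S$ from [APT], and in particular the following facts.

**(F1) Matrices.** For a rectangular matrix $X$ over $D$, put $[X]=[X^*X]=[XX^*]$. If $y\ll[X]$, then $y\ll[Y]$ for all $Y$ near $X$. So, for fixed $s,r\in S$, the conditions $s\ll[X]+r$ and $s\ll\infty[X]$ are open in $X$, and the condition $[X]\le s$ is closed. For matrices $P,Q$ over the unitization of $D$,
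$$[PXQ]\le[X],\qquad [X+Y]\le[X]+[Y],\qquad [X]+[Y]\le\left[\begin{pmatrix}X&Z\\0&Y\end{pmatrix}\right].$$
For the last inequality, rescale the first block row and column to replace $Z$ by $tZ$, and let $t\to0$.

**(F2) Rørdam's lemma.** For positive contractions, write $b\prec b'$ if $b'b=b$. This implies $[b]\ll[b']$. If $z'\ll z=[a]$, functional calculus gives chains $b_0\prec\dots\prec b_n$ in $C^*(a)$, of any length, with $z'\ll[b_0]$.

If $b\prec b'$ and $[b']\le[c]$ with $c\in M_n(D)_+$, then $b=W^*W$ for a column $W\in\overline{cD^n}$. More generally, if $k[b']\le[c]$, there are $W_1,\dots,W_k\in\overline{cD^n}$ with $W_i^*W_j=\delta_{ij}b$.

**(F3) Axiom (O5).** If $y'\ll y$, $z'\ll z$ and $y+z\le x$, there is $c$ with $y'+c\le x\le y+c$ and $z'\le c$.

**(F4) Functionals** [ERS, R]. The functionals form a compact space, in which $\lambda_i\to\lambda$ if and only if
$$\limsup\lambda_i(x')\le\lambda(x)\le\liminf\lambda_i(x)\quad\text{for all }x'\ll x.$$
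Suppose $x'\ll x$, $\gamma\in(0,1)$, and $\hat x\le\sup f_n$ for an increasing sequence of lower semicontinuous linear functions $f_n$. Then $\gamma\widehat{x'}\le f_n$ for some $n$ [R, Lemma 2.2.5].

**(F5) Edwards' condition** [APRT1, Theorem 5.3]. For all $u,v\in S$ and every functional $\lambda$,
$$\sup\{\lambda(q):q\le u,v\}=\inf\{\lambda_1(u)+\lambda_2(v):\lambda=\lambda_1+\lambda_2\}.$$

**(F6) Weak divisibility** [TV1, TV2]. If $A$ is nowhere scattered, no hereditary subalgebra of $D$ has a nonzero finite-dimensional representation. Moreover, for $x'\ll x$ and $k\ge1$ there are $z_1,\dots,z_n$ with $kz_i\le x$ and $x'\ll\sum z_i$.

The algebra $A$ has the Global Glimm Property if and only if, for $k=2$ (equivalently, for all $k$) and all $x'\ll x$, there is $z$ with $kz\le x$ and $x'\le\infty z$. By interpolating between $x'$ and $x$, one can then arrange $x'\ll\infty z$.

Call $x\in S$ *bounded* if $x\ll x^+$ for some $x^+$. Such an $x$ is dominated by a class from some $M_d(A)_+$. We use controlled comparison only through the following consequence: for every bounded $x$ there is $N=N_x\ge1$ such that
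$$y,z\le x\ \text{ and }\ 2\hat y\le\hat z\quad\Longrightarrow\quad y\le Nz. \tag{C}$$

We also use that completely positive contractive order zero maps from $M_k$ lift along surjections. This is projectivity of the cone over $M_k$ [L].

**Lemma 2.1.** *If $p'\ll p$ and $Mp\le x+\infty c$, there is $r$ with $Mr\le x$ and $p'\ll r+\infty c$.*

*Proof.* Let $I$ be the ideal generated by a representative of $c$, and use bars for images modulo $I$. Then $\bar y\le\bar z$ if and only if $y\le z+\infty c$ [APT, §5.1].

Write $x=[a]$ and choose $p'\ll p''\ll p$. By (F2), there are $W_1,\dots,W_M\in\overline{\bar a(D/I)}$ with $W_i^*W_j=\delta_{ij}b$, where $b$ is a positive contraction and $\bar p''\le[b]$. Lift the order zero map $e_{ij}\mapsto W_iW_j^*$ to an order zero map $\varphi\colon M_M\to\operatorname{her}(a)$. Then $r=[\varphi(e_{11})]$ satisfies $Mr\le x$ and $p''\le r+\infty c$. ∎

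**Lemma 2.2.** *Let $A$ be nowhere scattered, $\lambda$ a functional, $\lambda(q)<\infty$ and $k\ge1$. Then $\sup\{k\lambda(z):kz\le q\}=\lambda(q)$.*

*Proof.* We may assume $\lambda(q)=1$. Write $q=[b]$ with $b$ a positive contraction, and put $B=\operatorname{her}(b)$. The quasitrace $\tau$ corresponding to $\lambda$ has norm $\lim\tau(b^{1/n})=1$ on $B$. It extends to a normalized 2-quasitrace on the minimal unitization $\tilde B$ [BH, §II.2]. For a free ultrafilter $\omega$, the quotient
$$\mathcal M=\ell^\infty(\tilde B)\big/\{(x_n):\lim\nolimits_\omega\tau(x_n^*x_n)=0\}$$
is a finite AW\*-algebra with faithful quasitrace $\tau_\omega=\lim_\omega\tau$; see [BH, §I.4] and [H, §4]. The sequence $(b^{1/n})_n$ represents the unit, so $\ell^\infty(B)\to\mathcal M$ is onto.

Suppose $P$ is a central projection with $P\mathcal M$ of type $\mathrm I_m$. By (F6), $P$ annihilates the constant copy of $B$. Hence $\tau_\omega(P)\le1-\tau(b^{1/n})$ for all $n$, so $P=0$.

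Thus $\mathcal M$ is of type $\mathrm{II}_1$ and contains $M_k$ unitally [B, §19]. Lift this embedding to order zero maps $\varphi_n\colon M_k\to B$. The classes $z_n=[\varphi_n(e_{11})]$ satisfy $kz_n\le q$ and $\lambda(z_n)\ge\tau(\varphi_n(e_{11}))$. The right-hand side tends to $1/k$ along $\omega$. ∎

## 3. Generic matrices have almost maximal rank

In this section $A$ has controlled comparison. Fix a bounded $x$, and put
$$N=N_x,\qquad L=3N^2.$$
Fix a chain $b_0\prec b_1\prec\dots\prec b_6$ in $D$ with $4N[b_4]\le x$, and put $B=\operatorname{her}(b_4)$.

**Lemma 3.1.** *Let $\xi\in D^L$ be a column, $\eta>0$ and $M\ge1$. There are a contraction $V\in B^L$ and $r\ll r^+$ in $S$ such that*
$$\|V^*\xi b_1\|<\eta,\qquad [b_1(1-V^*V)]\le Nr,\qquad Mr^+\le N[b_4].$$
*Under* (Fin)*, one can take $r=r^+=0$.*

*Proof.* Split $\xi$ into columns $\xi_1,\dots,\xi_N\in D^{3N}$. Choose $\kappa>N^2/\eta^2$ and set
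$$E=b_4\otimes1_{3N},\quad g=\sum_i\xi_ib_1^2\xi_i^*,\quad c_0=\big(E(1-\kappa g)E\big)_+,\quad c=Ec_0^2E.$$
If $W=Ec_0Y$, then $W^*(1-\kappa g)W=Y^*c_0^3Y\ge0$. Hence
$$\kappa\,W^*gW\le W^*W\qquad\text{for all }W\in\overline{cD^{3N}}. \tag{3.1}$$

Put $p=N[b_3]$ and $q=N[b_4]$, so $p\ll q$ and $[g]\le p$. Since $c_0E^2c_0\ge c_0^3$, we have $[c_0]\le[c]\le3q$. Since $E^2\le c_0+\kappa EgE$, we get
$$3q\le p+[c]. \tag{3.2}$$
In particular $2q\le q+[c]$, and so $Mq\le q+\infty[c]$. Lemma 2.1 gives $r^+$ with $Mr^+\le q$ and $p\ll r^++\infty[c]$. Choose $r\ll r^+$ and $m$ with
$$p\le r+m[c]. \tag{3.3}$$

If $\lambda(p)=\infty$, then $\lambda([c]+r)=\infty$ by (3.3). If $\lambda(p)<\infty$, then $2\lambda(p)\le\lambda([c])$ by (3.2). Also $[c]+r\le4q\le x$. So (C) gives
$$[b_3]\le p\le N[c]+Nr.$$
By (F2), we can write $b_2=V^*V+R^*R$, where $[R]\le Nr$ and $V$ is a column with blocks $V_1,\dots,V_N\in\overline{cD^{3N}}$.

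As $V^*V\le b_2$, the column $V$ is a contraction and $V=Vb_3$. Thus its entries lie in $B$. We have $b_1(1-V^*V)=b_1R^*R$, which has class at most $Nr$. Finally, by (3.1),
$$\|V^*\xi b_1\|\le\sum_i\|V_i^*gV_i\|^{1/2}\le N\kappa^{-1/2}<\eta.$$

Now assume (Fin). It suffices to show that $q\le\infty[c]$, for then (3.3) holds with $r=0$. We use the scaling element construction of Blackadar and Cuntz. In the quotient $\bar D$ by the ideal generated by $c$, we have $2\bar q\le\bar p\ll\bar q$. Write $\bar q=[e]$ and choose $e_0\prec e_1\prec e_2$ in $C^*(e)$ with $\bar p\le[e_0]$. By (F2), there are $v_1,v_2\in\overline{e_0\bar D}$ with $v_i^*v_j=\delta_{ij}e_1$.

Then $u=v_1+(1-e_1)^{1/2}$ is an isometry in the unitization, and $u^*v_2=0$. The projection $P=1-uu^*$ lies in $\overline{e\bar De}$ and satisfies $Pv_2=v_2$. Hence $[P]\ge[e_1]\ge2\bar q\ge2[P]$. By (Fin), $P=0$, and so $\bar q=0$. ∎

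**Proposition 3.2.** *Let $j\ge0$, $\Phi\in M_{j+L,j}(D)$ and $\delta,\varepsilon>0$. There are $\Psi\in M_{j+L,j}(B)$ and $r\in S$ with*
$$\|\Psi\|<\delta,\qquad \hat r\le\varepsilon\hat x,\qquad j[b_0]\le[\Phi+\Psi]+r.$$

*Proof.* We use induction on $j$, the case $j=0$ being trivial. Let $j\ge1$, and put $n=j+L$ and $\eta=\delta/8$. Write the first column of $\Phi$ as $\binom{\alpha}{\xi}$ with $\xi\in D^{n-1}$.

Apply Lemma 3.1, with $M\ge2N/\varepsilon$, to the first $L$ entries of $\xi$, and pad the result with zeros. We get a contraction $V\in B^{n-1}$ and $r_1\in S$ with
$$\|V^*\xi b_1\|<\eta,\qquad [b_1(1-V^*V)]\le r_1,\qquad \hat r_1\le\tfrac\varepsilon2\hat x.$$
The matrix
$$G=\begin{pmatrix}1&V^*\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-V&1\end{pmatrix}=\begin{pmatrix}1-V^*V&V^*\\-V&1\end{pmatrix}$$
is invertible over $B+\mathbb C1$, with $\|G^{-1}\|\le4$. The $(1,1)$ entry of $G\Phi$ is $(1-V^*V)\alpha+V^*\xi$. Add to this entry the element $\psi=\eta b_1-V^*\xi b_1\in B$, which has norm less than $2\eta$. Call the resulting matrix $\begin{pmatrix}\alpha'&\beta\\\gamma&\Phi'\end{pmatrix}$. Then
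$$b_1\alpha'b_0=\eta b_0+\rho,\qquad\text{where }\rho=b_1(1-V^*V)\alpha b_0\text{ and }[\rho]\le r_1.$$

Apply the induction hypothesis to $\Phi''=\Phi'-\eta^{-1}\gamma b_1\beta$. We get $\Psi'$ over $B$ and $r_2\in S$ with
$$\|\Psi'\|<2\eta,\qquad \hat r_2\le\tfrac\varepsilon2\hat x,\qquad (j-1)[b_0]\le[\Phi''+\Psi']+r_2.$$
Put $\Psi=G^{-1}\operatorname{diag}(\psi,\Psi')$. It has entries in $B$ and norm less than $\delta$.

In $G(\Phi+\Psi)$, multiply the first row on the left by $b_1$ and the first column on the right by $b_0$. Then subtract $\rho$ from the corner. This gives
$$\begin{pmatrix}\eta b_0&b_1\beta\\\gamma b_0&\Phi'+\Psi'\end{pmatrix},$$
whose class is at most $[\Phi+\Psi]+r_1$. Subtracting $\eta^{-1}\gamma$ times the first row from the remaining rows gives a triangular matrix with diagonal blocks $\eta b_0$ and $\Phi''+\Psi'$. By (F1),
$$[b_0]+[\Phi''+\Psi']\le[\Phi+\Psi]+r_1.$$
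So $r=r_1+r_2$ works. ∎

**3.3. From matrices to elements.** Let $a_1,a_2\in D_+$ satisfy $n[b_6]\le[a_1]$ and $j[b_6]\le[a_2]$. By (F2), there are rows $s$ over $\overline{a_1D}$ and $t$ over $\overline{a_2D}$ with $s^*s=b_5\otimes1_n$ and $t^*t=b_5\otimes1_j$.

Given $\phi\in D$, put $\Phi=s^*\phi t\in M_{n,j}(D)$. Given $\Psi\in M_{n,j}(B)$, put $\psi=s\Psi t^*$. Since $b_5$ acts as a unit on $B$, we have $s^*(\phi+\psi)t=\Phi+\Psi$. Therefore
$$\psi\in\overline{a_1Da_2},\qquad\|\psi\|\le\|\Psi\|,\qquad[\Phi+\Psi]\le[a_1(\phi+\psi)a_2]. \tag{3.4}$$

## 4. Interpolation and halving

In this section $A$ is nowhere scattered and has controlled comparison. For a given $x$, the set $T=\{\lambda:\lambda(x)\le1\}$ is compact by (F4). For $y,z\le x$ and $\varepsilon>0$, homogeneity shows that $\hat y\le\hat z+\varepsilon\hat x$ if and only if $\lambda(y)\le\lambda(z)+\varepsilon$ for all $\lambda\in T$.

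**Proposition 4.1.** *Let $x$ be bounded and $0<\varepsilon<\varepsilon'$. Let $u_1,\dots,u_n\le x$, and let $y_i'\ll y_i\le x$ for $i=1,\dots,m$. Suppose that $\hat y_i\le\hat u_k+\varepsilon\hat x$ for all $i,k$. Then there is $w\le u_1,\dots,u_n$ with $\widehat{y_i'}\le\hat w+\varepsilon'\hat x$ for all $i$.*

*Proof.* It suffices to treat $n=2$. The general case follows by induction, inserting elements between $y_i'$ and $y_i$, and numbers between $\varepsilon$ and $\varepsilon'$. Write $u_k=[a_k]$, let $N$ and $L$ be as in §3, and fix $\varepsilon_1\in(\varepsilon,\varepsilon')$.

Let $\lambda\in T$ and put $\mu=\max_i\lambda(y_i)$. If $\lambda=\lambda_1+\lambda_2$, the hypothesis gives $\lambda_1(u_1)+\lambda_2(u_2)\ge\mu-\varepsilon$. By (F5), there is $q\le u_1,u_2$ with $\lambda(q)>\mu-\varepsilon_1$. For $j\geq 1$ large, Lemma 2.2 gives $z'\ll z$ with
$$(j+L)z\le q,\qquad j\lambda(z')>\mu-\varepsilon_1.$$
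By (F4), every $\lambda'$ in a neighbourhood of $\lambda$ satisfies $\max_i\lambda'(y_i')<j\lambda'(z')+\varepsilon_1$.

By compactness, there are finitely many triples $(j_l,z_l',z_l)$ with $z_l'\ll z_l$ and $(j_l+L)z_l\le u_1,u_2$, such that
$$\max_i\lambda(y_i')<\max_l j_l\lambda(z_l')+\varepsilon_1\qquad(\lambda\in T). \tag{4.1}$$

Let $U_l$ be the set of $\phi\in D$ such that $j_lz_l'\ll[a_1\phi a_2]+r$ for some $r$ with $\hat r\le(\varepsilon'-\varepsilon_1)\hat x$. This set is open by (F1).

It is also dense. Indeed, choose a chain with $z_l'\ll[b_0]$ and $[b_6]\le z_l$. Since $j_l+L\ge1+3N^2\ge4N$, we have $4N[b_4]\le x$. Density now follows from Proposition 3.2 and (3.4).

Choose $\phi\in\bigcap_lU_l$. By (4.1), the class $w=[a_1\phi a_2]$ has the required properties. ∎

**Proposition 4.2.** *For all $x'\ll x$ and $\varepsilon>0$, there is $w$ with $2w\le x$ and $\widehat{x'}\le2\hat w+\varepsilon\hat x$.*

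*Proof.* After shrinking $x$, we may assume that it is bounded. Put $\eta=\varepsilon/7$. By Lemma 2.2, (F4) and compactness, there are $y_i^0\ll y_i$ for $i=1,\dots,m$, with $2y_i\le x$ and
$$\lambda(x')<2\max_i\lambda(y_i^0)+\eta\qquad(\lambda\in T). \tag{4.2}$$
Choose $y_i^0\ll y_i^1\ll y_i^2\ll y_i$. By (F3), there are $c_i$ with
$$y_i^1+c_i\le x\le y_i+c_i.$$
For $\lambda\in T$ and all $i,k$, we have $\lambda(c_k)\ge\lambda(x)/2\ge\lambda(y_i)$. Proposition 4.1 therefore gives $t\le c_1,\dots,c_m$ with $\widehat{y_i^2}\le\hat t+\eta\hat x$ for all $i$.

By (F4) with $\gamma=1-\eta$ (we may assume $\eta<1$), there is $t'\ll t$ with
$$\widehat{y_i^1}\le\widehat{t'}+2\eta\hat x\qquad\text{for all }i.$$
By (F3), there is $s$ with $t'+s\le x\le t+s$. For $\lambda\in T$ and all $i$,
$$\lambda(s)\ge\lambda(x)-\lambda(c_i)\ge\lambda(y_i^1).$$
Proposition 4.1 now gives $w\le t',s$ with $\widehat{y_i^0}\le\hat w+3\eta\hat x$ for all $i$. Then $2w\le t'+s\le x$, and (4.2) gives $\widehat{x'}\le2\hat w+7\eta\hat x$. ∎

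## 5. Equivalence of (1), (2) and (3)

Condition (1) implies (2), (3) and (4) by the definitions and (F6). In the next two lemmas, assume (2).

**Lemma 5.1.** *For $x'\ll x$, $k\ge1$ and $\varepsilon\in(0,1)$, there is $y$ with $ky\le x$ and $(1-\varepsilon)\widehat{x'}\le k\hat y$.*

*Proof.* By [APTV, Proposition 4.5], this statement for $k=2$ implies it for all $k$. For $k=2$, we absorb the error in Proposition 4.2 into a small full element, following the idea of [APTV, Lemma 4.7].

Choose $n>2/\varepsilon$ and $x'\ll x''\ll x$. By (F6), there are $c'\ll c''\ll c$ and $m\geq 1$ with $nc\le x$ and $x''\le mc'$. By (F3), there is $d=[a]$ with
$$2c'+d\le x\le2c''+d,\qquad (n-2)c''\le d.$$
It follows that $(n-2)x\le nd$.

By (F2), there are $W_1,\dots,W_n\in\overline{aD}$ such that $b=\sum W_i^*W_i$ satisfies $(n-2)x'\ll[b]\le(n-2)x''$. Put $d_0=[\sum W_iW_i^*]$ and $m'=n(n-2)m$. Then
$$d_0\le d,\qquad [b]\le nd_0,\qquad d_0\le n[b]\le m'c'.$$
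Choose $d_0'\ll d_0$ with $(n-2)x'\le nd_0'$. Proposition 4.2, with tolerance $1/m'$, gives $w$ with $2w\le d_0$ and $\widehat{d_0'}\le2\hat w+\widehat{c'}$.

Put $y=w+c'$. Then $2y\le d+2c'\le x$ and $(1-2/n)\widehat{x'}\le\widehat{d_0'}\le2\hat y$. ∎

**Lemma 5.2.** *Let $x$ be bounded and $s,c\le x$. If $8N_x\hat s\le\hat c$, then $s\le c$.*

*Proof.* Put $N=N_x$ and let $s'\ll s$. By (F4), there is $c'\ll c$ with $4N\widehat{s'}\le\widehat{c'}$. Lemma 5.1 gives $w$ with $Nw\le c$ and $\widehat{c'}\le2N\hat w$. Thus $2\widehat{s'}\le\hat w$, and (C) gives $s'\le Nw\le c$. ∎

**Proof of (2)⇒(1).** Suppose $(k+1)x\le ky$ with $k\ge1$, and let $x'\ll x$. We show that $x'\le y$. After shrinking $x$ and then $y$, we may assume that both are bounded. Put $N=N_{x+y}$, and choose $x'\ll x''\ll x$.

By (F6), there are $z$ and $m$ with $16Nk\,z\le x$ and $x''\le mz$. By (F2), there are $g_1,\dots,g_m\in D_+$ with $[g_i]\le z$ and $x'\le[g_1+\dots+g_m]\le x$. Put $s_0=0$ and $s_i=[g_1+\dots+g_i]$. Then
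$$s_i\le x,\qquad s_i\le mz,\qquad s_{i+1}\le s_i+z.$$

We prove by induction that $s_i+z\le y$. For $i=0$, this follows from Lemma 5.2.

Suppose $s_i+z\le y$. Let $s'\ll s''\ll s_i$, and let $z'\ll z$ be large enough that $s''\le mz'$. By (F3), there is $c$ with
$$s'+c\le y\le s''+c,\qquad z'\le c.$$
If $\lambda(c)<\infty$, then $\lambda(z')$, $\lambda(s'')$ and $\lambda(y)$ are all finite, and
$$\lambda(c)\ge\lambda(y)-\lambda(x)\ge\lambda(x)/k\ge16N\lambda(z').$$
So Lemma 5.2 gives $2z'\le c$, whence $s'+2z'\le y$. Taking suprema gives $s_i+2z\le y$, and therefore $s_{i+1}+z\le y$.

Thus $x'\le s_m\le y$, and $A$ has strict comparison.

Finally, given $x'\ll x$ and $k\ge1$, apply Lemma 5.1 with $k/(1-\varepsilon)<k+1$. The resulting $y$ satisfies $ky\le x$, and $x'\le(k+1)y$ by strict comparison. So $A$ is pure. ∎

**Proof of (3)⇒(2).** Strict comparison implies controlled comparison, so §4 applies. Let $x'\ll x''\ll x$. Proposition 4.2 gives $w$ with $2w\le x$ and $\widehat{x''}\le2\hat w+\frac1{12}\hat x$. Then
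$$6\widehat{x''}\le\tfrac12\,\widehat{(x+\infty w)},$$
so $6x''\le x+\infty w$ by strict comparison. Lemma 2.1 gives $r$ with $6r\le x$ and $x'\ll r+\infty w$. Thus $y=w+r$ satisfies $\hat y\le\frac23\hat x$ and $x'\ll\infty y$.

Choose $y'\ll y$ with $x'\le\infty y'$, and repeat the argument for $y'\ll y$. We get $z$ with $\hat z\le\frac49\hat x$ and $x'\le\infty z$. Strict comparison gives $2z\le x$. By (F6), $A$ has the Global Glimm Property. ∎

## 6. Proof of (4)⇒(2)

Assume (4), and that $A$ is exact or satisfies (Fin). The hypothesis of exactness was suggested by the theorem of [O4]. It enters only through the next lemma.

**Lemma 6.1.** *Let $\theta$ be an element of an exact C\*-algebra, and let $\delta>0$. There are $M\ge1$ and a contraction $v\in M_M$ such that no \*-homomorphism $C^*(\theta)\to M_M$ sends $\theta$ to $\delta v$.*

*Proof.* Suppose not. Then $\|P(v)\|\le\|P(\theta/\delta)\|$ for every matrix contraction $v$ and every \*-polynomial $P$ without constant term. Every Hilbert space contraction is a \*-strong limit of finite-dimensional compressions, so the same inequality holds for it. Thus every C\*-algebra generated by one contraction is a quotient of $C^*(\theta)$.

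The full group algebra $C^*(\mathbb F_2)$ embeds into such an algebra. Indeed, represent it faithfully, write its generators as $e^{ih_1},e^{ih_2}$ with $h_1,h_2$ positive and invertible, and take $C^*(h_1+ih_2)$. This is a contradiction, because exactness passes to subalgebras and quotients and $C^*(\mathbb F_2)$ is not exact (Kirchberg, Wassermann; see [BO]). ∎

**Lemma 6.2.** *Let $x$ be bounded, let $N,L$ be as in §3, and put $K=L+N$. Let $z'\ll z$ and $a_1,a_2\in D_+$ satisfy $Kz\le[a_i]\le x$ for $i=1,2$. For every $\phi\in D$ and $\delta>0$, there is $\psi\in\overline{a_1Da_2}$ with*
$$\|\psi\|\le\delta,\qquad z'\ll\infty[a_1(\phi+\psi)a_2].$$

*Proof.* Choose a chain with $z'\ll[b_0]$ and $[b_6]\le z$. As $K\ge4N$, §3 applies. By (3.4), it suffices to prove the following. For every $\Phi\in M_{L+N,\,1+N}(D)$, there is $\Psi$ over $B$ with $\|\Psi\|\le\delta$ such that $b_0$ lies in the ideal $J$ generated by the entries of $\Phi+\Psi$.

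Let $\xi\in D^L$ and $\theta\in M_N(D)$ be the diagonal blocks of $\Phi$. We take
$$\Psi=\delta\operatorname{diag}(V,-\chi),$$
where $V$ comes from Lemma 3.1 with $\eta=\delta$, and $\chi\in M_N(B)$ is a contraction. We first arrange that
$$b_1(1-V^*V)\in J. \tag{6.1}$$
Under (Fin), take $r=0$ and $\chi=0$.

If $A$ is exact, first choose $M$ and $v=(v_{ij})$ for $\theta$ by Lemma 6.1. Then apply Lemma 3.1 with this $M$, obtaining $V$ and $r\ll r^+$. Since $Mr^+\le N[b_4]$, (F2) gives $d\prec d'$ with $r\le[d]$, and columns $W_1,\dots,W_M\in(\overline{b_4D})^N$ with $W_i^*W_j=\delta_{ij}d'$. Put $\chi=\sum v_{ij}W_iW_j^*$.

Suppose a representation $\pi$ annihilates $J$ but not $d$. Take a unit vector $\zeta$ in the range of $\pi(d)$. The vectors $\pi(W_i)\zeta$ are orthonormal. Their span reduces $\pi(\chi)$, which acts there as $v$. Since $\pi(\theta)=\delta\pi(\chi)$, this contradicts the choice of $v$. Hence $d\in J$, and (6.1) follows.

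In both cases, modulo $J$ we have
$$0=V^*(\xi+\delta V)b_1=V^*\xi b_1+\delta b_1.$$
As $\|V^*\xi b_1\|<\delta$, the image of $b_1$ in $D/J$ has norm less than one. Since $b_0=b_1^nb_0$ for all $n$, we get $b_0\in J$. ∎

**Proof of (4)⇒(2).** Let $x'\ll x$. We must find $w$ with $2w\le x$ and $x'\le\infty w$. We may assume that $x$ is bounded. Let $K$ be as in Lemma 6.2. Choose $e\prec e'$ and $x''$ with $x'\ll x''\ll[e]$ and $[e']\le x$.

*Step 1: an element with at least two nonzero spectral values.* By (F6) and (F2), there are finitely many pairs $z_i'\ll z_i$ with $x''\le\sum z_i'$, and elements $a_{i1},a_{i2}\in\operatorname{her}(e)_+$ with
$$a_{i1}a_{i2}=0,\qquad Kz_i\le[a_{i1}],[a_{i2}].$$
For each $i$, the self-adjoint $h\in\operatorname{her}(e)$ with $z_i'\ll\infty[a_{i1}ha_{i2}]$ form an open set. This set is dense by Lemma 6.2: replace $h$ by $h+\psi+\psi^*$, and note that $a_{i1}\psi^*=0$.

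Choose $h$ in all these sets with $\|h\|<1$, and put $g=e'+h$. Then $(1-\|h\|)e'\le g\le2e'$. So $g$ is positive and $\operatorname{her}(g)=\operatorname{her}(e')$. Also $a_{i1}ga_{i2}=a_{i1}ha_{i2}$.

For $t>0$, put $\beta_t=(g-t)_+$ and $\gamma_t=g\,(t-g)_+$. Let $I_t$ be the intersection of the ideals that they generate. Suppose an irreducible representation $\pi$ annihilates every $I_t$. Since $\ker\pi$ is prime, $\pi(g)$ has at most one nonzero spectral value. So $\pi(g)$ is a multiple of a projection that acts as a unit on $\pi(\operatorname{her}(e))$, and $\pi(a_{i1}ga_{i2})=0$ for all $i$. It follows that representatives of $x''$ lie in the ideal generated by the $I_t$.

*Step 2: two orthogonal elements.* Each $I_t$ is generated by $I_t\cap\operatorname{her}(\gamma_t)$. Hence there are $t_1>\dots>t_n$ and positive $f_l\in I_{t_l}\cap\operatorname{her}(\gamma_{t_l})$ such that $f=\sum f_l$ satisfies $x'\ll\infty[f]$. Choose $\varepsilon>0$ with $x'\ll\infty[(f-\varepsilon)_+]$, and put
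$$a_1=(f-\varepsilon)_+,\qquad a_2=(\varepsilon-f)_+\,g\,(\varepsilon-f)_+.$$
These are orthogonal elements of $\operatorname{her}(g)$, so $[a_1]+[a_2]\le x$.

Let $\pi$ be a representation with $\pi(f)\ne0$. Let $l$ be least with $\pi(f_l)\ne0$, and put $\beta=\beta_{t_l}$. Then $\pi(\beta)\ne0$, because $f_l\in I_{t_l}$. Also $\pi(f\beta)=0$, because $f_k\beta=0$ for $k\ge l$. Hence
$$\pi(\beta a_2\beta)=\varepsilon^2\pi(\beta g\beta)\ne0.$$
Therefore $f$, and with it $a_1$, lies in the ideal generated by $a_2$.

*Step 3: a common lower bound.* By Step 2, the set $a_1Da_2$ generates the same ideal as $a_1$. Each of its elements has class at most $[a_1]$ and at most $[a_2]$. So (F6) gives finitely many $y_l'\ll y_l$ with $Ky_l\le[a_1],[a_2]$ and $x'\le\infty\sum y_l'$.

By (F1) and Lemma 6.2, each condition $y_l'\ll\infty[a_1\phi a_2]$ defines an open dense set of $\phi\in D$. Choose $\phi$ satisfying all of them, and put $w=[a_1\phi a_2]$. Then $2w\le[a_1]+[a_2]\le x$ and $x'\le\infty w$. ∎

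This completes the proof of Theorem A.

## 7. Proof of Theorem C

The use of characteristic classes over infinite products follows Villadsen [V] and Hirshberg–Rørdam–Winter [HRW]. The cohomology computation is the Dickson polynomial form of the Borsuk–Ulam theorem, familiar from hyperplane mass partition problems [MVZ].

Let
$$\Gamma=\prod_{i\ge1}\mathbb Z/2,\qquad Y=\prod_{i\ge1}S^{2^{i-1}},\qquad U=\bigotimes_{n\ge1}M_2.$$
The $i$-th factor of $\Gamma$ acts antipodally on the $i$-th sphere. The factors numbered $2n-1$ and $2n$ act on the $n$-th tensor factor of $U$ by conjugation with $\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $\begin{pmatrix}1&0\\0&-1\end{pmatrix}$, respectively. These conjugations commute, and we obtain a continuous action of the compact group $\Gamma$. Define
$$A=C(Y,U)^\Gamma.$$

For $m=2n$, let $A_n\subseteq A$ consist of the functions that depend only on the first $m$ spheres and take values in the first $n$ tensor factors. This is the section algebra of a locally trivial $M_{2^n}$-bundle over
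$$X_m=\prod_{i=1}^m\mathbb{RP}^{2^{i-1}}.$$
Averaging over $\Gamma$ shows that $\bigcup A_n$ is dense in $A$. So $A$ is separable, unital and nuclear, and every point evaluation $A\to U$ is onto.

**$A$ is nowhere scattered.** An irreducible representation $\pi$ restricts on the central subalgebra $C(Y/\Gamma)$ to evaluation at some orbit $\Gamma y$. Since $a^*a\le\|a(\cdot)\|^2$ and $\|a(\cdot)\|^2\in C(Y/\Gamma)$, the equality $a(y)=0$ implies $\pi(a)=0$. Thus $\pi(A)\cong U$, and $\pi(A)$ contains no nonzero compact operator. Hence no quotient of $A$ has a nonzero elementary ideal.

**Every self-adjoint $h\in A$ is scalar at some point of $Y$.** Let $\tau$ be the trace of $U$. The quantity $\min_y\|h(y)-\tau(h(y))1\|$ is continuous in $h$, so we may assume $h\in A_n$.

The nonidentity tensor products of Pauli matrices form a real basis of the traceless self-adjoint part of $M_{2^n}$. The group $(\mathbb Z/2)^m$ acts on these $2^m-1$ basis vectors by its nontrivial characters, each occurring exactly once. So $h-\tau(h)1$ is a section of the real vector bundle
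$$E=\bigoplus_{0\ne\alpha\in\mathbb F_2^m}L_1^{\alpha_1}\otimes\dots\otimes L_m^{\alpha_m}$$
over $X_m$, where $L_i$ is the tautological line bundle of the $i$-th factor.

Put $t_i=w_1(L_i)$. Then $H^*(X_m;\mathbb F_2)=\mathbb F_2[t_1,\dots,t_m]/(t_i^{2^{i-1}+1})$. By Moore's determinant identity, the top Stiefel–Whitney class of $E$ is
$$\prod_{\alpha\ne0}(\alpha_1t_1+\dots+\alpha_mt_m)=\det\big(t_i^{2^{j-1}}\big)_{i,j}=\sum_{\sigma\in S_m}\prod_it_i^{2^{\sigma(i)-1}}.$$
A summand vanishes if $\sigma(i)>i$ for some $i$. Only the identity permutation remains, and it contributes $\prod_it_i^{2^{i-1}}\ne0$. Therefore every section of $E$ has a zero, which proves the claim.

Now let $a,b\in A_+$ be orthogonal. At some $y$, the element $a(y)-b(y)$ is scalar. Then $a(y)=0$ or $b(y)=0$, so $a$ and $b$ are not both full.

The Global Glimm Property would give a full square-zero element $g\in A$, and $g^*g$ and $gg^*$ would be orthogonal and full. So $A$ does not have the Global Glimm Property. ∎

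## References

- [APRT1] R. Antoine, F. Perera, L. Robert, H. Thiel, *Edwards' condition for quasitraces on C\*-algebras*, arXiv:1909.12787.
- [APRT2] R. Antoine, F. Perera, L. Robert, H. Thiel, *Traces on ultrapowers of C\*-algebras*, J. Funct. Anal. 286 (2024).
- [APT] R. Antoine, F. Perera, H. Thiel, *Tensor products and regularity properties of Cuntz semigroups*, Mem. Amer. Math. Soc. 251 (2018).
- [APTV] R. Antoine, F. Perera, H. Thiel, E. Vilalta, *Pure C\*-algebras*, arXiv:2406.11052.
- [B] S. K. Berberian, *Baer \*-rings*, Springer, 1972.
- [BH] B. Blackadar, D. Handelman, *Dimension functions and traces on C\*-algebras*, J. Funct. Anal. 45 (1982).
- [BO] N. Brown, N. Ozawa, *C\*-algebras and finite-dimensional approximations*, AMS, 2008.
- [BR] B. Blackadar, M. Rørdam, *On the OpenAI resolution of the quasitrace problem for C\*-algebras*, arXiv:2612.08292.
- [EHSSTW] S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.
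- [ERS] G. Elliott, L. Robert, L. Santiago, *The cone of lower semicontinuous traces on a C\*-algebra*, Amer. J. Math. 133 (2011).
- [H] U. Haagerup, *Quasitraces on exact C\*-algebras are traces*, C. R. Math. Acad. Sci. Soc. R. Can. 36 (2014).
- [HRW] I. Hirshberg, M. Rørdam, W. Winter, *$C_0(X)$-algebras, stability and strongly self-absorbing C\*-algebras*, Math. Ann. 339 (2007).
- [L] T. Loring, *Lifting solutions to perturbing problems in C\*-algebras*, AMS, 1997.
- [MVZ] P. Mani-Levitska, S. Vrećica, R. Živaljević, *Topology and combinatorics of partitions of masses by hyperplanes*, Adv. Math. 207 (2006).
- [O1] OpenAI, *A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness*, preprint, 2026, github.com/openai/math.
- [O2] OpenAI, *Cuntz comparison and Jiang–Su absorption*, ibid.
- [O3] OpenAI, *Nuclear dimension and Jiang–Su stability without elementary subquotients*, ibid.
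- [O4] OpenAI, *Weak pure infiniteness and O-infinity absorption*, ibid.
- [R] L. Robert, *The cone of functionals on the Cuntz semigroup*, Math. Scand. 113 (2013).
- [SV] A. Seth, E. Vilalta, *Continuous functions over a pure C\*-algebra*, arXiv:2602.14809.
- [T] H. Thiel, *Ranks of operators and pureness of C\*-algebras*, arXiv:2610.06761.
- [TV1] H. Thiel, E. Vilalta, *The Global Glimm Property*, Trans. Amer. Math. Soc. 376 (2023).
- [TV2] H. Thiel, E. Vilalta, *Nowhere scattered C\*-algebras*, J. Noncommut. Geom. 18 (2024).
- [V] J. Villadsen, *Simple C\*-algebras with perforation*, J. Funct. Anal. 154 (1998).
- [W] W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).
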